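\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\E}{\mathrm{E}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Gaussian Mixtures with Equal Weights Are Hard to Learn}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cost of learning a mixture of $k$ Gaussians in $\R^d$ when no
mixing weight is small. For separated components with a common covariance
matrix, the exponent of $d$ is known to drop from $k$ to $\log k$. We show
that this does not extend to general covariances. For equal weights we prove
a statistical query lower bound $d^{\Omega(k/\log k)}$, and a bound
$d^{\Omega((k/\log k)^{1/4})}$ when the components are also almost disjoint.
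For polynomially small weights we give a reduction from continuous learning
with errors.

The hard mixtures come from a deconvolution equation in the logarithm of the
squared observation. The transform of its kernel has a real zero, which is
absent in the centred case.
\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^d$ whose law is a Gaussian mixture
\begin{equation}\label{eq:mix}
\sum_{j=1}^k w_j\,N(\mu_j,\Sigma_j)
\end{equation}
with unknown weights, means and covariances. The task is to learn this law in
total variation from independent observations. For fixed $k$ this takes
polynomial time (Moitra and Valiant (2010)). The algorithm of Bakshi et al.\
(2022) needs time $d^{O(k)}$, multiplied by a function of $k$ and the accuracy.
Diakonikolas, Kane and Stewart (2017) proved that statistical query algorithms
cannot avoid the factor $d^{\Omega(k)}$. Bruna et al.\ (2021) and Gupte et al.\
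(2022) derived hardness from lattice problems.

These lower bounds use a row of thin parallel components whose weights follow
a Gaussian profile. The outer components have extremely small weights, and
they are essential. Buhai and Steurer (2023) showed that a separated mixture
with a common covariance and weights at least $k^{-O(1)}$ can be told from a
Gaussian in quasi-polynomial time. Anderson et al.\ (2024) cluster separated
mixtures with a common covariance in time $d^{O(\log^2(1/w_{\min}))}$ from
$d^{O(\log(1/w_{\min}))}$ observations, up to factors that depend only on the
smallest weight $w_{\min}$. For separated centred components with arbitrary
covariances they obtain a fixed power of $d$.

This leaves open whether a lower bound on the weights makes the general model
(\ref{eq:mix}) easier. For equal weights the best lower bound known to us is
$d^{\Omega(\log k)}$, due to Diakonikolas et al.\ (2025). The upper bounds have
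an exponent that is a power of $k$, even for separated components (Bakshi et
al.\ (2020)). We show that a power of $k$ is necessary. For equal weights we
determine the exponent up to a factor $\log k$ in the statistical query model.

Our starting point is the method of van Es, Spreij and van Zanten (2003) for
estimating a volatility density. They take logarithms of squares to turn a
Gaussian scale mixture into a convolution, and invert it by dividing by a gamma
function. We apply the same transformation to the likelihood ratios of a curve
of noncentred Gaussians, and use the resulting equation to construct mixing
distributions.

Section~\ref{sec:con} derives this equation and explains the construction.
Section~\ref{sec:res} contains the theorems and a discussion of their scope.
In Section~\ref{sec:proof} the theorems are reduced to lemmas, which are proved
in Section~\ref{sec:tech}.

\section{Construction of the mixtures}\label{sec:con}

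A mixture is hard to detect if it differs from $N(0,I_d)$ only in a hidden
subspace of low dimension and has many Gaussian moments there. So we first look
for a mixture on the line, with few components and equal weights, that shares
$m$ moments with a standard normal variable $Z$.

Write $\phi$ for the density of $Z$. For $a>0$ consider the closed curve of laws
\[
Q_\theta=N(a\sin\theta\cos\theta,\ \cos^2\theta),\qquad
-\tfrac{\pi}{2}\le\theta\le\tfrac{\pi}{2}.
\]
It passes through $Q_0=N(0,1)$ and $Q_{\pm\pi/2}=\delta_0$. Put
\[
g(y)=e^{ay-y^2/2},\qquad G(\theta)=e^{a^2\sin^2\theta/2},\qquad
W(\theta)=G(\theta)\cos\theta .
\]
Expanding the square shows that, for $|\theta|<\pi/2$, the density of $Q_\theta$ is
\begin{equation}\label{eq:ratio}
\phi(x)\,g(rx)/W(\theta),\qquad r=\tan\theta .
\end{equation}
Thus the likelihood ratios form a scale family. The sum $g(rx)+g(-rx)$ depends
only on $\log x^2+\log r^2$, so symmetric mixing over the curve is a convolution
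in $\log x^2$. Such a convolution multiplies $|x|^s$ by a constant. For $0<s<2$
we have
\begin{equation}\label{eq:conv}
\int_0^\infty\big(g(rx)+g(-rx)-2\big)\,\frac{dr}{r^{1+s}}=M_a(s)\,|x|^s ,
\end{equation}
where termwise integration of the series for $\cosh(ay)$ gives
\begin{equation}\label{eq:M}
M_a(s)=2^{-s/2}\sum_{j=0}^\infty\frac{(2a^2)^j}{(2j)!}\,\Gamma(j-s/2).
\end{equation}
At $s=-1-2it$ this series is a constant multiple of the characteristic function
of $\log(Z+a)^2$. For $a=0$ it is the gamma function used by van Es et al.\
(2003), which never vanishes. By contrast, for every $0<\lambda\le\frac12$ there
is an $a=a(\lambda)>0$ with $M_a(\lambda)=0$, see Lemma~\ref{lem:zero}.

At this zero, (\ref{eq:conv}) says informally that $Q_0$ is an average of the
other laws on the curve, with a mixing measure of infinite mass near $\theta=0$.
The first $m$ moments barely change for $|\theta|\le m^{-3}$. If we cut off there
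and take $\lambda=1/\log m$, the normalized mixing density is at least of order
$1/\log m$ on almost the whole curve. This suggests that about $m\log m$ equally
weighted points suffice.

We need some notation to make this precise. For a polynomial $p$ let
\[
u_p(\theta)=\int p\,dQ_\theta,\qquad U_p(r)=\E p(Z)g(rZ).
\]
By (\ref{eq:ratio}), $U_p(\tan\theta)=W(\theta)u_p(\theta)$. The integral in
(\ref{eq:conv}) converges absolutely, so Fubini's theorem gives
\begin{equation}\label{eq:key}
\int_0^\infty\big(U_p(r)+U_p(-r)-2U_p(0)\big)\,\frac{dr}{r^{1+s}}
=M_a(s)\,\E|Z|^sp(Z).
\end{equation}
A \emph{trigonometric polynomial of degree $m$} will mean a real function
$\sum_{|j|\le m}c_je^{2ij\theta}$. The mean and variance of $Q_\theta$ have degree
one, so $u_p$ has degree $m$ if $\deg p\le m$. Integrals and norms in $\theta$ are
taken over $[-\pi/2,\pi/2]$. For given $a$, $m$ and $K$ we use the following
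condition on a law $\mu$ on $\R$ with finite moments.

\medskip
\noindent{\bf Condition Q.} Every polynomial $p$ with $\deg p\le m$ and
$u_p\ge0$ satisfies
\[
\|u_p\|_1\le K\int p\,d\mu .
\]

We verify it for $N(0,1)$ and, using (\ref{eq:key}) at $s=1$ as well, for the law
\[
\Ray(dx)=\tfrac12|x|e^{-x^2/2}\,dx .
\]
The second law matters because $N(0,I_2)$ is obtained by placing $\Ray$ on a
uniformly random line through the origin. Components on different lines are
automatically separated.

\section{Results}\label{sec:res}

Throughout, $c$ and $C$ denote positive absolute constants, whose values may
change from line to line. We write $\TV$ for total variation distance.

\begin{thm}\label{thm:mom}
For all sufficiently large $m$, each of the following holds for some $a>0$ with
$e^{a^2/2}\le m^5$.
\begin{enumerate}
\item[(i)] For every $n\ge Cm\log m$ there are $\theta_1,\dots,\theta_n$, with
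$\theta_1=-\pi/2$, such that $n^{-1}\sum_iQ_{\theta_i}$ has the same first $m$
moments as $N(0,1)$.
\item[(ii)] For every $n\ge Cm^3\log m$ there are $\theta_1,\dots,\theta_n$, with
$\cos\theta_i\ge m^{-5}/2$, such that $n^{-1}\sum_iQ_{\theta_i}$ has the same first
$m$ moments as $\Ray$.
\end{enumerate}
\end{thm}

We recall the statistical query model (Kearns (1998), Feldman et al.\ (2017)).
An algorithm adaptively submits measurable functions $f:\R^d\to[-1,1]$. For each
it receives a number within a \emph{tolerance} $t$ of $\E f(X)$. This corresponds
to using about $t^{-2}$ observations. The algorithm \emph{detects} a family of
laws if, for all admissible answers, it decides correctly with probability at
least $2/3$ whether $X$ has law $N(0,I_d)$ or a law in the family.

\begin{thm}\label{thm:sq}
Let $k\ge C$ and $d\ge k^3$. In each of the following cases there is a family of
mixtures of at most $k$ nondegenerate Gaussians in $\R^d$, with equal weights,
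whose detection with tolerance $d^{-m/9}$ requires at least $e^{\sqrt d/10}$
queries.
\begin{enumerate}
\item[(i)] Here $m=\lfloor ck/\log k\rfloor$, and every mixture has total variation
distance at least $1/(2k)$ from $N(0,I_d)$.
\item[(ii)] Here $m=\lfloor c(k/\log k)^{1/4}\rfloor$, and
$\eta\in[d^{-m/200},\frac12]$ is arbitrary. Every mixture has distance at least
$1-\eta$ from $N(0,I_d)$, and its components have pairwise distances at least
$1-\eta$.
\end{enumerate}
\end{thm}

The last theorem is not restricted to statistical queries. In the
\emph{continuous learning with errors} problem (CLWE) one receives independent
pairs $(x,z)$ with $x\sim N(0,I_d)$. Under the null hypothesis $z$ is uniform on
$\R/\mathbb Z$ and independent of $x$. Under the alternative
\begin{equation}\label{eq:clwe}
z=\sqrt d\,\langle v,x\rangle+d^{-8}Z \pmod 1,
\end{equation}
with fresh noise $Z$ for each pair and one hidden, uniformly random unit vector
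$v$. Bruna et al.\ (2021) give a polynomial-time quantum reduction to this
decision problem from the worst-case lattice problems GapSVP and SIVP with
polynomial approximation factors. As is customary for CLWE, we count operations
on real numbers.

\begin{thm}\label{thm:clwe}
Let $d$ be large. Consider the mixtures of at most $d^C$ Gaussians in $\R^{d+1}$
whose weights are at least $d^{-C}$ and whose covariances have eigenvalues in
$[d^{-C},1]$. Suppose that, for each such mixture, an algorithm returns with
probability $0.9$ a density within total variation distance $1/3$. Suppose also
that running the algorithm and evaluating the density take time $T\le e^{d/4}$.
Then CLWE can be decided with probability at least $2/3$ in time $Td^{O(1)}$.
\end{thm}

Before turning to the proofs we comment on these statements.

\begin{rem}
The law $N(0,I_d)$ is itself a mixture with equal weights. A learner with error
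below $1/(4k)$ therefore detects the family in Theorem~\ref{thm:sq}(i). This rules
out statistical query learners of cost $f(k,\eps)\,d^{o(k/\log k)}$ at accuracy
$\eps$, for any function $f$. The exponent is within a factor $\log k$ of that in
Bakshi et al.\ (2022). Part (ii) applies at constant accuracy. It shows that the
common covariance in Buhai and Steurer (2023) cannot be dropped, as far as
statistical query methods are concerned. Theorem~\ref{thm:clwe} excludes every
quasi-polynomial learner for polynomially small weights, unless CLWE has a
quasi-polynomial algorithm.
\end{rem}

\begin{rem}
We do not know whether the logarithm in part (i) is necessary, and we do not claim
that the power $1/4$ in part (ii) is optimal. The mixtures behind
Theorem~\ref{thm:clwe} have unequal weights and overlapping components.
\end{rem}

\begin{rem}
The series (\ref{eq:M}) equals
$2^{-s/2}\Gamma(-s/2)\,{}_1F_1(-s/2;1/2;a^2/2)$. Its first positive zero is known
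from the exit time of Brownian motion across a square-root boundary, see Breiman
(1967) and Shepp (1967). The connection is that $N(B_\tau,1-\tau)$ averages to
$N(0,1)$ for a Brownian motion $B$ and any stopping time $\tau\le1$. The proofs
below do not use this.
\end{rem}

\section{Proof of the theorems}\label{sec:proof}

Theorem~\ref{thm:mom} rests on three lemmas. The first passes from Condition Q to
equal weights. It is a version of the design theorem of Kane (2015), which was
also used by Diakonikolas et al.\ (2025). See Bondarenko et al.\ (2013) for the
topological method.

\begin{lem}\label{lem:design}
Let $\mu$ satisfy Condition Q, let $0\le\delta\le1/(20m^2K)$ and let $n\ge20mK$.
Then there are $\theta_1,\dots,\theta_n$ with $|\theta_i|\le\pi/2-\delta$ and
$\theta_1=-\pi/2+\delta$ such that $n^{-1}\sum_iQ_{\theta_i}$ has the same first $m$
moments as $\mu$.
\end{lem}

\begin{lem}\label{lem:normal}
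For large $m$ and $a=a(1/\log m)$, the law $N(0,1)$ satisfies Condition Q with
$K=C\log m$.
\end{lem}

\begin{lem}\label{lem:ray}
There is a $c_0>0$ such that, for large $m$ and $a=a(c_0/(m^2\log m))$, the law
$\Ray$ satisfies Condition Q with $K=Cm^2\log m$.
\end{lem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:mom}]
Combine the lemmas, with $\delta=0$ for (i) and $\delta=m^{-5}$ for (ii). The bound
on $a$ follows from Lemma~\ref{lem:zero}.
\end{proof}

To make the components nondegenerate we smooth them. If $Y$ has law $\mu$ on
$\R^q$, let $S_\tau\mu$ be the law of $\sqrt{1-\tau}\,Y$ plus an independent
$N(0,\tau I_q)$ vector, and extend $S_\tau$ linearly to finite measures. This
operator fixes $N(0,I_q)$ and preserves equality of the moments up to order $m$.
We have $S_\tau Q_\theta=N(b,\sigma^2)$ with $\tau\le\sigma^2\le1$ and
$b^2\le a^2(1-\sigma^2)$. Maximizing the likelihood ratio gives
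\begin{equation}\label{eq:bound}
\frac{dS_\tau Q_\theta}{dN(0,1)}\le\tau^{-1/2}e^{a^2/2}.
\end{equation}
If $Q_\theta$ is placed on a line through the origin of $\R^2$ and then smoothed,
the corresponding bound is $\tau^{-1}e^{a^2/2}$.

Let $A$ be a finite measure on $\R^q$, and let $V$ be a matrix with $q$ orthonormal
columns. We write $A_V$ for the product of $A$, placed on the range of $V$, and the
standard normal law on the orthogonal complement. The next lemma is the argument of
Diakonikolas, Kane and Stewart (2017), in the form we need.

\begin{lem}\label{lem:sq}
Let $q\in\{1,2\}$. Let the law $A$ have the moments of $N(0,I_q)$ up to order $m$,
and a likelihood ratio to $N(0,I_q)$ that is bounded by $B$. If $d\ge\max(C,m^3)$ and
$2B\le d^{m/40}$, then detecting the family $\{A_V\}$ in $\R^d$ with tolerance
$d^{-m/9}$ requires at least $e^{\sqrt d/10}$ queries.
\end{lem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sq}]
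For (i), apply Theorem~\ref{thm:mom}(i) with $n=k$ and put
$A=k^{-1}\sum_iS_\tau Q_{\theta_i}$, where $\tau=(4k)^{-4}$. Its first component is
$N(0,\tau)$. Testing on $[-\tau^{1/4},\tau^{1/4}]$ gives
\[
\TV(A,N(0,1))\ge(1-\tau^{1/2})/k-\tau^{1/4}\ge1/(2k).
\]
By (\ref{eq:bound}) we may take $B=16k^2m^5$. Then $2B\le d^3$, and
Lemma~\ref{lem:sq} applies.

For (ii), put $b=2m+1$ and $n=\lfloor k/b\rfloor$. For small $c$,
Theorem~\ref{thm:mom}(ii) applies with this $n$. Let $A_{il}$ be the law of
$Y_i(\cos\psi_{il},\sin\psi_{il})$, where $Y_i\sim Q_{\theta_i}$ and
\[
\psi_{il}=\frac{\pi i}{nb}+\frac{2\pi l}{b},\qquad 1\le i\le n,\quad 1\le l\le b .
\]
For a monomial of degree at most $m$, averaging over $l$ is the same as averaging
over a uniform angle. Hence the equal mixture of the $A_{il}$ has the moments of
$N(0,I_2)$ up to order $m$. So does
\[
A=\frac1{nb}\sum_{i,l}S_\tau A_{il},\qquad \tau=\Big(\frac{\eta}{4k^3}\Big)^4 .
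\]

Since $b$ is odd, the $nb$ supporting lines are distinct and equally spaced, at
angles $\pi/(nb)\ge\pi/k$. Let $D_{il}$ consist of the points within $\tau^{1/4}$ of
the line of $A_{il}$ whose norm exceeds $k\tau^{1/4}$. These sets are disjoint, because
$\arcsin(1/k)\le\pi/(2k)$. The law $S_\tau A_{il}$ has standard deviation
$\tau^{1/2}$ across its line and at least $\cos\theta_i\ge k^{-2}$ along it. Therefore
\[
S_\tau A_{il}(D_{il})\ge1-\tau^{1/2}-k^3\tau^{1/4}\ge1-\eta/2 .
\]
The union of the sets has standard normal measure at most $k\tau^{1/4}\le\eta/2$.
This proves both claims about distances. Finally, $B=\tau^{-1}m^5$ satisfies
$2B\le d^5\eta^{-4}\le d^{m/40}$ for large $k$, and Lemma~\ref{lem:sq} applies.
\end{proof}

For Theorem~\ref{thm:clwe} we use lines whose slopes form an arithmetic
progression. Put
\[
\eps=d^{-2},\qquad\rho=d^{-8},\qquad\tau=\frac{\rho^2}{1+\rho^2},\qquad
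w_j=\frac{\eps}{\pi(1+j^2\eps^2)} .
\]
Let $\Ray_j$ be the law $\Ray$ placed on the line $\{(\xi,y):\xi=j\eps y\}$, and let
$\nu=\sum_{j\in\mathbb Z}w_j\Ray_j$. Its total mass is
$\coth(\pi/\eps)=1+O(e^{-d})$. The first of the following lemmas simulates
$S_\tau\nu$, and the second replaces it by a finite mixture.

\begin{lem}\label{lem:sim}
There is a randomized procedure that turns $d^{O(1)}$ CLWE pairs into one vector of
$\R^{d+1}$ in time $d^{O(1)}$, with the following properties. Under the null hypothesis
the vector is standard normal. Under (\ref{eq:clwe}) its law is within $O(e^{-d/2})$ of
$(S_\tau\nu)_V$ in total variation, where $V$ has columns $(v,0)$ and $(0,1)$.
\end{lem}

\begin{lem}\label{lem:finite}
There is a mixture $A$ of at most $d^C$ Gaussians in $\R^2$, with weights at least
$d^{-C}$ and covariance eigenvalues in $[\tau,1]$, such that
$\TV(A,S_\tau\nu)=O(e^{-d/2})$.
\end{lem}

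\begin{proof}[\bf Proof of Theorem~\ref{thm:clwe}]
The lines with $|j|\le d^3$ carry all but $O(1/d)$ of the mass of $\nu$. Their
$\tau^{1/4}$-neighbourhood has $S_\tau\nu$-measure $1-O(1/d)$, and standard normal
measure $O(d^3\tau^{1/4})=O(1/d)$. Hence $\TV(A,N(0,I_2))=1-O(1/d)$.

Run the learner on independent vectors from Lemma~\ref{lem:sim}. It reads at most $T$
of them. Up to total variation $O(Te^{-d/2})=o(1)$, they form a sample from
$N(0,I_{d+1})$ or from $A_V$. With probability $0.9-o(1)$, the distance from the returned
density $\hat f$ to the standard normal density $\phi_{d+1}$ is at most $1/3$ in the first
case and at least $2/3-o(1)$ in the second. This distance is the standard normal
expectation of $(1-\hat f/\phi_{d+1})_+\in[0,1]$. A constant number of evaluations
estimates it well enough to decide.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

\subsection{Analytic properties}

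We locate the zero of $M_a$ and turn (\ref{eq:key}) into a mean value formula. We
repeatedly use that a trigonometric polynomial $u\ge0$ of degree $m\ge1$ satisfies
\begin{equation}\label{eq:trig}
\|u'\|_1\le2m\|u\|_1,\qquad
\|u^{(l)}\|_\infty\le(2m)^l\,m\|u\|_1\quad(l=0,1,2).
\end{equation}
The case $l=0$ holds because each of the $2m+1$ coefficients has modulus at most
$\|u\|_1/\pi$. The rest follows from Bernstein's inequality in $L^1$ and $L^\infty$, see
Zygmund (1959), Chapter X.

\begin{lem}\label{lem:zero}
For $0<\lambda\le\frac12$ there is a unique $a=a(\lambda)>0$ with $M_a(\lambda)=0$. It
satisfies
\[
c/\lambda\le e^{a^2/2}\le C/\lambda^2,\qquad M_a(1)\le C/\lambda .
\]
\end{lem}

\begin{proof}[\bf Proof]
By (\ref{eq:M}), the equation $M_a(\lambda)=0$ reads
\begin{equation}\label{eq:zero}
\sum_{j\ge1}\frac{(2a^2)^j}{(2j)!}\,\Gamma(j-\lambda/2)
=\frac2\lambda\,\Gamma(1-\lambda/2).
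\end{equation}
The left side increases continuously from $0$ to $\infty$ with $a$. For $j\ge1$ we have
\[
c\,j!/j^2\le\Gamma(j-\lambda/2)\le C\,j!/j,\qquad
4^j/(2j)\le\tbinom{2j}{j}\le4^j .
\]
So the $j$th term lies between $c(a^2/4)^j/j!$ and $C(a^2/2)^j/j!$, and summing gives
the bounds on $e^{a^2/2}$. In the series for $M_a(1)$ the term $j=0$ is negative, and
$\Gamma(j-\frac12)\le C\,\Gamma(j-\lambda/2)$ for $j\ge1$. The last bound now follows
from (\ref{eq:zero}).
\end{proof}

\begin{lem}\label{lem:mean}
Let $m$ be large, $m^{-3}\le\lambda\le1/\log m$ and $a=a(\lambda)$. Define
\[
\kappa(\theta)=\frac{G(\theta)\cos^\lambda\theta}{|\sin\theta|^{1+\lambda}}\,
1_{\{|\tan\theta|>m^{-3}\}} .
\]
If $\deg p\le m$ and $u=u_p\ge0$, then
\[
\Big|\frac{2m^{3\lambda}}{\lambda}\,u(0)-\int u\kappa\Big|\le Cm^{-3}\|u\|_1 .
\]
\end{lem}

\begin{proof}[\bf Proof]
At $s=\lambda$ the right side of (\ref{eq:key}) vanishes. Substituting $r=\tan\theta$, the
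part of the integral over $r>m^{-3}$ equals $\int u\kappa-2m^{3\lambda}u(0)/\lambda$.

Lemma~\ref{lem:zero} gives $a^2=O(\log m)$. Thus for $|\theta|\le m^{-3}$ the functions $W$
and $W'$ are bounded and $W''=O(\log m)$. With (\ref{eq:trig}) this gives
$|U_p''(r)|\le Cm^3\|u\|_1$ for $|r|\le m^{-3}$. Since $m^{3\lambda}\le e^3$, the remaining
part of the integral has modulus at most
\[
Cm^3\|u\|_1\int_0^{m^{-3}}r^{1-\lambda}\,dr\le Cm^{-3}\|u\|_1 .\qedhere
\]
\end{proof}

\subsection{Proof of Lemmas \ref{lem:design}--\ref{lem:finite}}

\begin{proof}[\bf Proof of Lemma~\ref{lem:design}]
Let $\Theta=[-\pi/2+\delta,\pi/2-\delta]$, and give the finite-dimensional space
\[
\mathcal V=\Big\{u_p:\ \deg p\le m,\ \int p\,d\mu=0\Big\}
\]
the $L^2$ inner product. It suffices to find nodes in $\Theta$, starting at its left
endpoint, with $\sum_ih(\theta_i)=0$ for all $h\in\mathcal V$.

Take $f=u_p\in\mathcal V$ and let $F=\max f$. Condition Q for the polynomial $F-p$ gives
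$\|F-f\|_1\le KF$. In particular $F>0$ unless $f=0$. By (\ref{eq:trig}),
\[
\|f'\|_1\le2mKF,\qquad\|f'\|_\infty\le2m^2KF ,
\]
so the maximum of $f$ on $\Theta$ is at least $0.9F$.

For $\zeta>0$ let $P_f$ be the law on $\Theta$ with density proportional to
$(f-F/2)_++\zeta$. On the unit sphere of $\mathcal V$, both $F$ and
$\int_\Theta(f-F/2)_+$ are bounded away from zero, by compactness. We can therefore fix
$\zeta$ so small that $\int f\,dP_f\ge F/3$ on that sphere.

Let $\theta_i(f)$ be the quantile of $P_f$ of order $(i-1)/n$, with $\theta_1(f)$ the left
endpoint. The density is positive, so the quantiles depend continuously on
$f\in\mathcal V$. On each quantile interval compare $f$ with its value at the left end.
For $f$ on the sphere this gives
\[
\frac1n\sum_if(\theta_i(f))\ge\int f\,dP_f-\frac{\|f'\|_1}{n}\ge\frac F3-\frac F{10}>0 .
\]
Define the continuous map $\Phi:\mathcal V\to\mathcal V$ by
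$\langle\Phi(f),h\rangle=\sum_ih(\theta_i(f))$. Then $\langle\Phi(f),f\rangle>0$ on the
sphere. If $\Phi$ had no zero in the unit ball, Brouwer's theorem would give a fixed point
of $-\Phi/\|\Phi\|$, contradicting this inequality. A zero of $\Phi$ provides the nodes.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:normal}]
Let $u=u_p\ge0$ and $\lambda=1/\log m$. Where $|\tan\theta|$ and $\cos\theta$ both exceed
$m^{-3}$, we have $\kappa\ge e^{-3}$. The complementary set has length $O(m^{-3})$, so by
(\ref{eq:trig}) it contributes $O(m^{-2})\|u\|_1$ to $\|u\|_1$. Hence
$\int u\kappa\ge c\|u\|_1$. Lemma~\ref{lem:mean} now gives $\|u\|_1\le Cu(0)\log m$, and
$u(0)=\E p(Z)$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:ray}]
Let $\lambda=c_0/(m^2\log m)$ with $c_0\le1$. The constants in the estimates up to
(\ref{eq:u0}) do not depend on $c_0$, once $m$ is so large that $\lambda\ge m^{-3}$. Let
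$u=u_p=\sum c_je^{2ij\theta}\ge0$ and put $J=\int uW$. Since
$dr/r^2=d\theta/\sin^2\theta$, identity (\ref{eq:key}) at $s=1$ becomes
\begin{equation}\label{eq:two}
M_a(1)\,\E|Z|p(Z)=
\int_0^{\pi/2}\frac{u(\theta)+u(-\theta)-2u(0)}{\sin^2\theta}\,d\theta
+\int\frac{W-1}{\sin^2\theta}\,u\,d\theta .
\end{equation}
The first term equals $-2\pi\sum|j|c_j$. Positivity of the Fej\'er kernel gives
$\sum(m-|j|)c_j\ge0$, so this term is at least $-2\pi m\,u(0)$.

For the second term write $t=\sin^2\theta$. The function
\[
\log\big(W(1-t/2)\big)=a^2t/2+\tfrac12\log(1-t)+\log(1-t/2)
\]
is concave in $t$ and vanishes at $t=0$. It is positive at $t=1-m^{-3}$ for large $m$,
because $e^{a^2/2}\ge cm^2$. So outside the set $D=\{\cos\theta<m^{-3/2}\}$ we have $W\ge1$
and $(W-1)/t\ge W/2$. On $D$ we have $(W-1)/t\ge W/2-2$, and (\ref{eq:trig}) gives
$\int_Du\le Cm^{-1/2}\|u\|_1$. For large $m$ it follows that
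\begin{equation}\label{eq:J}
\|u\|_1\le2J,\qquad\int\frac{W-1}{\sin^2\theta}\,u\,d\theta\ge\frac J3 .
\end{equation}

It remains to bound $u(0)$. As $a^2\le m$, the Taylor sum
$\sum_{j\le m}(a^2\sin^2\theta/2)^j/j!$ lies between $G/2$ and $G$, by Markov's inequality
for a Poisson variable. Thus $uG$ and $uG\cos^2\theta$ are within a factor two of
nonnegative trigonometric polynomials of degree $3m$. By (\ref{eq:trig}),
\[
\|uG\|_\infty\le6m\|uG\|_1,\qquad\|uG\cos^2\theta\|_\infty\le6mJ .
\]
By the first bound, a set $\{\cos\theta<c/m\}$ carries at most half of $\|uG\|_1$, and hence
$\|uG\|_1\le CmJ$. We also have $\kappa\le CG/|\sin\theta|$. Use the second bound where
$|\theta|\le\pi/4$, and the bound on $\|uG\|_1$ elsewhere. This gives
$\int u\kappa\le CmJ\log m$, and Lemma~\ref{lem:mean} yields
\begin{equation}\label{eq:u0}
2\pi m\,u(0)\le C\lambda m^2J\log m=Cc_0J .
\end{equation}
Choose $c_0$ so that the right side is at most $J/12$. By (\ref{eq:two}) and (\ref{eq:J}),
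\[
M_a(1)\,\E|Z|p(Z)\ge J/4\ge\|u\|_1/8 .
\]
Taking $p=1$ shows that $M_a(1)>0$. The lemma follows from $M_a(1)\le C/\lambda$ and
$\E|Z|p(Z)=\sqrt{2/\pi}\int p\,d\Ray$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:sq}]
Let $L$ be the likelihood ratio of $A$, and put $h_V(x)=L(V^\top x)-1$. We work in
$L^2(N(0,I_d))$, where $\|h_V\|^2\le B$. The Hermite expansion of $L-1$ starts above degree
$m$, in any orthonormal coordinates. Choosing coordinates in which $V^\top V'$ is diagonal
gives
\[
|\langle h_V,h_{V'}\rangle|\le B\,\|V^\top V'\|_{\rm op}^{m+1}.
\]
A coordinate of a uniform unit vector exceeds $s$ in modulus with probability at most
$2e^{-ds^2/2}$. So for fixed $V$ and uniformly distributed $V'$,
\[
P\big(\|V^\top V'\|_{\rm op}>d^{-1/4}\big)\le8e^{-\sqrt d/8}.
\]

Put $t=d^{-m/9}$ and fix a query $f$. Suppose that $\{V:\langle f,h_V\rangle>t\}$ has
probability $\alpha>0$, and let $\bar h$ be the average of $h_V$ over this set. Then
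\[
t^2\le\|\bar h\|^2\le Bd^{-m/4}+8Be^{-\sqrt d/8}/\alpha .
\]
The first term on the right is at most $t^2/2$, so $\alpha\le8d^{m/4}e^{-\sqrt d/8}$. The same
holds for $-f$. Since $m\le d^{1/3}$, for large $d$ the standard normal expectation of $f$ is
an admissible answer under $A_V$, except for a set of $V$ of probability at most
$e^{-\sqrt d/9}$.

Give this answer whenever it is admissible. An algorithm with fewer than $e^{\sqrt d/10}$
queries then sees the same answers under $N(0,I_d)$ and under a random $A_V$, except with
probability $e^{-\sqrt d/90}<1/3$. It cannot be correct with probability $2/3$ in both cases.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:sim}]
We adapt the rejection step of Bruna et al.\ (2021), letting the frequency depend on a new
coordinate. Draw $y\sim N(0,1)$ and put
\[
\omega=\frac1{\sqrt{1+\rho^2}\,\eps|y|},\qquad
H_y(\xi)=\frac1{\omega\rho}\sum_{j\in\mathbb Z}\phi\Big(\frac{\xi-j/\omega}{\rho}\Big).
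\]
Completing the square gives
\begin{equation}\label{eq:fan}
\phi(\xi)H_y(\xi)=\sum_{j\in\mathbb Z}\eps|y|\,\phi(j\eps y)\,
\frac1{\sqrt\tau}\,\phi\Big(\frac{\xi-\sqrt{1-\tau}\,j\eps y}{\sqrt\tau}\Big).
\end{equation}
Let $h(y)$ be the integral of (\ref{eq:fan}) over $\xi$. We always have $h(y)\le1+\eps|y|$.
Poisson summation gives $h(y)\ge1$, and $h(y)=1+O(e^{-d})$ for $|y|\le\sqrt d$. It also gives
$H_y=1+O(e^{-d})$ uniformly when $\omega\ge d^9$.

If $|y|>\sqrt d$ or $\omega\ge d^9$, draw $x\sim N(0,I_d)$. Otherwise
$d^{3/2}/2\le\omega<d^9$. Take $l=\lceil\omega^2/d\rceil$ fresh pairs $(x_i,z_i)$ and form
\[
x=\frac{\sqrt d}{\omega}\sum_ix_i,\qquad z=\sum_iz_i\pmod1 .
\]
Then $x\sim N(0,\sigma^2I_d)$ with $\sigma^2=ld/\omega^2\in[1,1+4/d^2]$. Under the alternative,
$z=\omega\langle v,x\rangle+\rho\sqrt l\,Z$ modulo one. Let $\vartheta$ be the density of
$N(0,\rho^2(\omega^2-l))$ modulo one. Its maximum is $\vartheta(0)\le1+1/\rho$. Accept $x$ with
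probability
\[
\exp\big(-\tfrac12(1-\sigma^{-2})\|x\|^2\big)\,\vartheta(z)/\vartheta(0).
\]

The conditional expectation of $\vartheta(z)$ given $x$ is $1$ under the null hypothesis and
$H_y(\langle v,x\rangle)$ under the alternative. An accepted vector therefore has density
$\phi_d(x)$ or $\phi_d(x)H_y(\langle v,x\rangle)/h(y)$, respectively. The acceptance probability
is at least $\sigma^{-d}/\vartheta(0)\ge d^{-8}/4$. Try at most $d^{10}$ times. If all trials
fail, which has probability $O(e^{-d})$, draw $x\sim N(0,I_d)$. Return
\[
\big(x,\ \sqrt{1-\tau}\,y+\sqrt\tau\,Z'\big)
\]
with a fresh standard normal $Z'$.

Under the null hypothesis the result is standard normal. Under the alternative, the density of
$(x,y)$ is within $O(e^{-d/2})$ of $\phi_d(x)H_y(\langle v,x\rangle)\phi(y)$ in $L^1$. On the line
$\xi=j\eps y$, the change of variable $y\mapsto y\sqrt{1+j^2\eps^2}$ identifies the measure
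$\eps|y|\phi(j\eps y)\phi(y)\,dy$ with $w_j\Ray_j$. Formula (\ref{eq:fan}) applies $S_\tau$ to the
first coordinate of $\nu$, and the last step of the procedure applies it to the second.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:finite}]
Put $m=\lceil4d/\tau\rceil$, $j_0=8m^2$ and $t_j=1/(1+j^2\eps^2)$. The number $t_j$ is the squared
cosine of the angle between the $j$th line and the $y$-axis. Every moment of
$\Ray_j+\Ray_{-j}$ of order at most $m$ is a polynomial in $t_j$ of degree at most $m/2$.

We first reduce to finitely many lines. Replace the measure
$\varpi=\sum_{j\ge j_0}w_j\delta_{t_j}$ on $[0,t_{j_0}]$ by its Gaussian quadrature with $m$ nodes.
For each node, use the two lines with that squared cosine. This leaves the moments of $\nu$ up
to order $m$ unchanged.

Each quadrature weight is $\int\ell^2\,d\varpi$ for a polynomial $\ell$ of degree $m-1$ that equals
one at the node. By Markov's inequality for polynomials, $|\ell|\ge\frac12$ at all points of
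$[0,t_{j_0}]$ within $t_{j_0}/(4m^2)$ of a maximum point of $|\ell|$ on that interval. Since
$j_0\eps\ge1$, we have
\[
t_j-t_{j+1}\le\frac{2t_{j_0}}{j_0}=\frac{t_{j_0}}{4m^2}\quad(j\ge j_0),\qquad
t_{j_0^2}\le\frac{t_{j_0}}{4m^2}.
\]
So $|\ell(t_j)|\ge\frac12$ for some $j_0\le j\le j_0^2$, and the weight is at least $w_{j_0^2}/4$.
We now have $d^{O(1)}$ lines, each of weight at least $d^{-C}$.

On each line replace $\Ray$ by the mixture of Theorem~\ref{thm:mom}(ii), with
$n=\lceil Cm^3\log m\rceil$. The resulting measure $\nu'$ has the same mass as $\nu$ and the same
moments up to order $m$. Let $A$ be $S_\tau\nu'$ divided by this mass. It has the required number
of components, weights and covariances.

To bound the distance, write $S_\tau=S_{\tau'}S_{\tau'}$ with $1-\tau'=\sqrt{1-\tau}$, so that
$\tau'\ge\tau/2$. On likelihood ratios in $L^2(N(0,I_2))$, the operator $S_{\tau'}$ multiplies the
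Hermite component of degree $l$ by $(1-\tau')^{l/2}$. The ratio of $S_{\tau'}\nu'$ has norm at most
$d^C$, by the planar form of (\ref{eq:bound}). The same is true of $S_{\tau'}\nu$. Indeed, for each
line the ratio is a product of a transverse factor, bounded by $(\tau')^{-1/2}$, and a smoothing of
$\sqrt{\pi/2}\,|x|$, of norm at most $\sqrt{\pi/2}$.

The difference of the two ratios has no Hermite component of degree at most $m$. Applying
$S_{\tau'}$ once more gives
\[
\TV(S_\tau\nu,S_\tau\nu')\le d^C(1-\tau)^{m/4}\le d^Ce^{-d}.
\]
The normalization adds $O(e^{-d})$.
\end{proof}

\section*{References}

\small
\begin{verse}

Anderson, P., Bafna, M., Buhai, R.-D., Kothari, P.K.\ and Steurer, D.\ (2024), Dimension reduction
via sum-of-squares and improved clustering algorithms for non-spherical mixtures, arXiv preprint.

Bakshi, A., Diakonikolas, I., Hopkins, S.B., Kane, D.M., Karmalkar, S.\ and Kothari, P.K.\ (2020),
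Outlier-robust clustering of Gaussians and other non-spherical mixtures, {\em Proc.\ FOCS 2020}.

Bakshi, A., Diakonikolas, I., Jia, H., Kane, D.M., Kothari, P.K.\ and Vempala, S.S.\ (2022),
Robustly learning mixtures of $k$ arbitrary Gaussians, {\em Proc.\ STOC 2022}.

Bondarenko, A., Radchenko, D.\ and Viazovska, M.\ (2013), Optimal asymptotic bounds for spherical
designs, {\em Ann.\ of Math.} {\bf 178}, 443--452.

Breiman, L.\ (1967), First exit times from a square root boundary, {\em Proc.\ Fifth Berkeley Symp.\
Math.\ Statist.\ Probab.}, Vol.\ II, Part 2, 9--16.

Bruna, J., Regev, O., Song, M.J.\ and Tang, Y.\ (2021), Continuous LWE, {\em Proc.\ STOC 2021}.

Buhai, R.-D.\ and Steurer, D.\ (2023), Beyond parallel pancakes: quasi-polynomial time guarantees for
non-spherical Gaussian mixtures, {\em Proc.\ COLT 2023}.

Diakonikolas, I., Kane, D.M., Karmalkar, S., Lee, J.C.H.\ and Pittas, T.\ (2025), On learning parallel
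pancakes with mostly uniform weights, {\em Proc.\ ICML 2025}.

Diakonikolas, I., Kane, D.M.\ and Stewart, A.\ (2017), Statistical query lower bounds for robust
estimation of high-dimensional Gaussians and Gaussian mixtures, {\em Proc.\ FOCS 2017}.

van Es, B., Spreij, P.\ and van Zanten, H.\ (2003), Nonparametric volatility density estimation,
{\em Bernoulli} {\bf 9}, 451--465.

Feldman, V., Grigorescu, E., Reyzin, L., Vempala, S.S.\ and Xiao, Y.\ (2017), Statistical algorithms
and a lower bound for detecting planted cliques, {\em J.\ ACM} {\bf 64}, Article 8.

Gupte, A., Vafa, N.\ and Vaikuntanathan, V.\ (2022), Continuous LWE is as hard as LWE \& applications
to learning Gaussian mixtures, {\em Proc.\ FOCS 2022}.

Kane, D.M.\ (2015), Small designs for path-connected spaces and path-connected homogeneous spaces,
{\em Trans.\ Amer.\ Math.\ Soc.} {\bf 367}, 6387--6414.

Kearns, M.\ (1998), Efficient noise-tolerant learning from statistical queries, {\em J.\ ACM} {\bf 45},
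983--1006.

Moitra, A.\ and Valiant, G.\ (2010), Settling the polynomial learnability of mixtures of Gaussians,
{\em Proc.\ FOCS 2010}.

Shepp, L.A.\ (1967), A first passage problem for the Wiener process, {\em Ann.\ Math.\ Statist.}
{\bf 38}, 1912--1914.

Zygmund, A.\ (1959), {\em Trigonometric Series}, second edition, Cambridge University Press.

\end{verse}

\end{document}
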